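# The Tracy–Widom law for dense random graphs with given degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform distribution on graphs with prescribed degrees is a standard null model for networks with heterogeneous nodes. We center and scale the adjacency matrix of such a graph using the maximum entropy edge probabilities, and prove that the extreme eigenvalues of the resulting residual matrix have the same limit as those of the Gaussian orthogonal ensemble. The result holds uniformly over all dense degree sequences that are tame in the sense of Barvinok and Hartigan, with no regularity assumption. It also gives a calibrated spectral goodness-of-fit test for the $\beta$-model, in which one parameter is estimated for every node.

## 1. Introduction

A common way to decide whether a network has structure beyond its degrees is to compare it with a uniformly random simple graph having the same degrees. Structure of low rank, such as communities, shows up in extreme eigenvalues. One therefore needs the distribution of the extreme eigenvalues under this null model, whose edges are tied together by $n$ exact constraints.

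For regular graphs much is known. Tracy–Widom fluctuations were proved by Bauerschmidt, Huang, Knowles and Yau (2020) and Huang and Yau (2023) for ranges of growing degrees, by He (2024) for dense graphs, and by Huang, McKenzie and Yau (2024) for fixed degree. These proofs use switchings adapted to regular graphs.

For unequal degrees the available results are much coarser. Chatterjee, Diaconis and Sly (2011) and Barvinok and Hartigan (2013) describe the dense graph in cut norm. Limiting spectral distributions are known for the configuration model (Dembo, Lubetzky and Zhang, 2016) and for matrices with given margins (Lyu and Mukherjee, 2024; Duan, Lyu and Powell, 2026). Tikhomirov and Youssef (2019) bound the second singular value up to a constant factor for certain directed degree sequences. The general transference principle of Lyu and Mukherjee carries very rare events from independent entries to fixed margins. Its cost is $\exp(Cn\log n)$, which is too large to locate a spectral edge.

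In this paper we prove edge universality for every tame dense degree sequence (Theorem 3.1). The matrix we study is the standardized residual of the adjacency matrix from its maximum entropy fit. We are not aware of an earlier proof, in this generality, even that its norm tends to 2.

The starting point is the analysis of residual matrices by Lei (2016), which extends that of Bickel and Sarkar (2016). Fitting a block model perturbs the noise matrix by about $n^{-1/2}$ in norm, far more than the Tracy–Widom scale $n^{-2/3}$. Lei shows that this does not matter: the perturbation lives on a small deterministic subspace, and the few eigenvectors near the edge are almost orthogonal to that subspace.

We treat *conditioning* on the degrees as a perturbation of a similar kind. The Fourier integral used for enumeration by McKay and Wormald (1990) and Barvinok and Hartigan (2013) writes the uniform law as a mixture of independent-edge models with complex edge probabilities. The main part of their mean shift disappears when a subspace of dimension $O(\log^2 n)$ is projected out. Our new step reaches these complex models from ordinary ones by polynomial extrapolation. The use of Chebyshev polynomials at the edge follows Feldheim and Sodin (2010). Polynomial inequalities in an auxiliary parameter are used, in a different way, by Chen, Garza-Vargas, Tropp and van Handel (2024).

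The theorem also calibrates a test. Zhang and Amini (2023) remark that it is unclear how to extend the largest singular value test to degree-corrected models, and they develop a chi-square test instead. Fu, Hu and Keita (2024) propose a statistic with a normal limit. We obtain the Tracy–Widom test for the $\beta$-model, the logistic degree-corrected model with one community (Corollary 3.2), together with a power bound (Theorem 3.3).

**Glossary.** For a symmetric matrix $Y$, the eigenvalues are $\lambda_1(Y)\ge\lambda_2(Y)\ge\cdots$, and
$$y_j(Y)=n^{2/3}(\lambda_j(Y)-2).$$
The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $|x|_p$ is the $\ell^p$ norm of a vector. We write $y_\pm=\max(\pm y,0)$. The matrix $W$ is an $n\times n$ GOE matrix with off-diagonal variance $1/n$, and $T_k$ is the Chebyshev polynomial of degree $k$.

## 2. Graphs with given degrees and the residual matrix

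Let $d=(d_1,\dots,d_n)$ be a sequence of positive integers with even sum. Let $\mathcal G(d)$ be the set of adjacency matrices of simple graphs on $\{1,\dots,n\}$ with these degrees. For $\beta\in\mathbb R^n$ put
$$P_{ij}(\beta)=\frac{e^{\beta_i+\beta_j}}{1+e^{\beta_i+\beta_j}}\quad(i\ne j),\qquad P_{ii}(\beta)=0 .$$
In the $\beta$-model the edges are independent with these probabilities. The probability of a graph depends only on its degrees, so given the degrees the graph is uniform on $\mathcal G(d)$. The likelihood equations are
$$\sum_{j}P_{ij}(\beta)=d_i,\qquad 1\le i\le n. \tag{1}$$
For $n\ge3$ they have at most one solution. When it exists, $P=P(\beta)$ is the maximum entropy matrix of $d$. We assume that $d$ is *$\delta$-tame*:

**(A1)** Equation (1) has a solution, and $\delta\le P_{ij}\le1-\delta$ for all $i\neq j$, where $\delta>0$ does not depend on $n$.

For example, (A1) holds for large $n$ whenever all $d_i/(n-1)$ lie in a fixed interval $(u,v)$ with $0<u<v<1$ and $(u+v)^2<4u$, such as $(0.25,0.74)$ (Barvinok and Hartigan, 2013, Theorem 2.1).

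The residual matrix of $A\in\mathcal G(d)$ is
$$H_{ij}=\frac{A_{ij}-P_{ij}}{\sqrt{nP_{ij}(1-P_{ij})}}\quad(i\ne j),\qquad H_{ii}=0. \tag{2}$$
It is a function of the observed graph alone. By analogy with Lei (2016), we consider the following test of the $\beta$-model:
$$\text{reject if (1) has no solution or if }\ n^{2/3}(\|H\|-2)\ge t_{\alpha/2}. \tag{3}$$
Here $t_{\alpha/2}$ is the upper $\alpha/2$ quantile of the Tracy–Widom law $TW_1$.

## 3. Asymptotic distribution and power

### 3.1. The asymptotic distribution

For fixed $k$, the vector $(y_j(W))_{j\le k}$ converges in distribution to a vector $(\mathfrak a_j)_{j\le k}$ with continuous marginals, and $\mathfrak a_1\sim TW_1$ (Tracy and Widom, 1996; Ramírez, Rider and Virág, 2011).

**Theorem 3.1 (Edge universality for given degrees).** *Let $d=d^{(n)}$ satisfy (A1), and let $A$ be uniform on $\mathcal G(d)$. For every fixed $k$, each of the vectors*
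$$\big(n^{2/3}(\lambda_j(H)-2)\big)_{j\le k},\qquad \big(n^{2/3}(-\lambda_{n+1-j}(H)-2)\big)_{j\le k}$$
*converges in distribution to $(\mathfrak a_j)_{j\le k}$.*

The sequence $d^{(n)}$ is arbitrary, so the convergence is uniform over $\delta$-tame degrees. For regular graphs of degree proportional to $n$, the theorem agrees with He (2024), including the shift of the edge found there.

Theorem 3.1 is proved in Section A.3. We compress $H$ to the complement of a small deterministic subspace and consider polynomial statistics of the compression. Each Fourier mode of the degree constraint contributes the value at $t=\mathrm i$ of a polynomial $g(t)$. For real $t$ up to nearly $\sqrt n$, $g(t)$ is an expectation under a genuine independent-edge model. Individual eigenvalues at the edge can be resolved by polynomials of degree barely above $\sqrt n$, so extrapolating from real $t$ to $\mathrm i$ loses only a factor $n^{o(1)}$. A second application of the same argument shows that the compression can be undone.

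### 3.2. Type I error control

**Corollary 3.2 (Asymptotic level).** *Let $A$ follow the $\beta$-model with $\max_i|\beta_i|$ bounded uniformly in $n$, and compute $H$ from the maximum likelihood estimate. Then the conclusion of Theorem 3.1 holds, and the test (3) rejects with probability at most $\alpha+o(1)$. The same bound holds conditionally on any degree sequence satisfying (A1).*

Thus estimating $n$ parameters requires no correction to the centering or the scaling.

### 3.3. Asymptotic power

**Theorem 3.3 (Power).** *Let $A$ have independent edges and mean $P^*$, and put $D_n=\inf_\beta\|P^*-P(\beta)\|$. Whenever (1) has a solution,*
$$\|H\|\ge 2n^{-1/2}D_n-O_P(1).$$
*Hence the power of (3) tends to one if $D_n/\sqrt n\to\infty$. This holds for a block model with a fixed matrix $(B_{kl})$ of edge probabilities in $(0,1)$ and communities of size at least $cn$, unless $2\operatorname{logit}B_{kl}=\operatorname{logit}B_{kk}+\operatorname{logit}B_{ll}$ for all $k,l$.*

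The excluded block models are themselves $\beta$-models. Corollary 3.2 and Theorem 3.3 are proved in Section A.4.

## 4. Discussion

Fixing all the degrees is an event of probability $\exp(-\Theta(n\log n))$ under the fitted model, and it changes the covariance of the entries. Nevertheless it leaves the limiting edge statistics of the standardized matrix unchanged. The proof shows why no outlier appears. The constraint enters through the matrix $I-Q$ in (14), where $Q$ is positive semidefinite, so it can only weaken the coupling between the removed subspace and the rest.

Density is used in the enumeration bound (7) and in the length of the extrapolation interval, and our argument does not cover sparse degree sequences. We also do not treat the unstandardized matrix $A-P$, or degree-corrected models with several communities. The results are asymptotic, and we have not studied their finite sample accuracy.

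## Appendix: Proofs

### Additional notation

Constants $c,C>0$ do not depend on $n$ and may change from line to line, and $n$ is always large. An event has *overwhelming probability* if it fails with probability $O(n^{-D})$ for every $D$. We write $\xi\prec\zeta$, or $\xi=O_\prec(\zeta)$, if for each $\varepsilon>0$ we have $|\xi|\le n^\varepsilon\zeta$ with overwhelming probability, uniformly in all parameters. For matrices this refers to the operator norm. Put
$$k_n=n^{1/2}(\log n)^{1/4},\qquad h=n^{-1/3}(\log n)^{1/2},\qquad a=2+2h .$$

Under (A1) all $\beta_i+\beta_j$ with $i\ne j$ are bounded, and hence so are all $\beta_i$. For all $i,j$ let
$$\sigma_{ij}=\tfrac12\operatorname{sech}\big((\beta_i+\beta_j)/2\big),\qquad \Sigma=(\sigma_{ij}).$$
Then $\sigma_{ij}^2=P_{ij}(1-P_{ij})$ for $i\ne j$.

Let the columns of $V$ be an orthonormal basis of the span of the vectors $(\beta_i^l)_{i\le n}$, $0\le l\le\log^2n$. Let the columns of $U$ be an orthonormal basis of its orthogonal complement. Write $Y^\circ=U^TYU$. Since $\operatorname{sech}$ is analytic in a strip, polynomials of degree $l$ approximate it on a bounded interval within $Ce^{-cl}$. Applying this to each column of $\Sigma$ gives
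$$\|U^T\Sigma\|\le n^{-10}. \tag{4}$$

We use Chebyshev's growth inequality: a polynomial of degree $k$ that is bounded by 1 on $[-1,1]$ is bounded by $\exp(k\operatorname{arccosh}|u|)$ for real $|u|\ge1$.

### A.1. Results from random matrix theory

Let $\omega_0$ be a small constant and $n^{-1/2}\le\omega\le\omega_0$. Call a real symmetric matrix $X$ *$\omega$-Wigner* if its entries on and above the diagonal are independent and centered, with variances $S_{ij}$ satisfying $\mathbb E|X_{ij}|^l\le C_lS_{ij}^{l/2}$ for all $l$, $S_{ii}\le2/n$, and
$$S_{ij}=\frac{1+\gamma_{ij}}n\quad(i\ne j),\qquad \max_{i\ne j}|\gamma_{ij}|\le\omega,\qquad \Big|n^{-2}\sum_{i\ne j}\gamma_{ij}\Big|\le\omega^2 .$$
Let $u_j$ be its unit eigenvectors, and let $G(z)=(X-z)^{-1}$ for $z=E+\mathrm i\eta$.

**Lemma A.1 (Norm, delocalization and counting).** *Let $X$ be $\omega$-Wigner.*

*(a) $\|X\|\le2+C\omega^2+O_\prec(n^{-2/3})$.*

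*(b) $|Ku_j|_2\prec n^{-1/2}\|K\|_F$ for every deterministic matrix $K$.*

*(c) Suppose $\omega\le n^{-1/3}$, $n^{-2/3}\le\eta\le n^{-1/4}$ and $|E-2|\le\eta$. For deterministic unit vectors $v,w$,*
$$v^T(G(z)+I)w\prec\sqrt\eta,\qquad \#\{j:\lambda_j(X)\ge2-\eta\}\prec n\eta^{3/2}.$$

*Proof.* Let $(m_i(z))$ solve $-1/m_i=z+(Sm)_i$ in the upper half-plane. Its average $\bar m$ is the Stieltjes transform of a symmetric probability measure, whose support has right endpoint $E_+$. Suppose that $S_{ij}\le C/n$, $(S^2)_{ij}\ge c/n$ and the $m_i$ are uniformly bounded. Ajanki, Erdős and Krüger (2017, Corollaries 1.3, 1.10, 1.14 and Theorems 1.7, 1.13) prove that $m$ extends continuously to the real line, that
$$\|X\|\le E_++O_\prec(n^{-2/3}),\qquad v^Tu_j\prec n^{-1/2},$$
and that, for $E\ge E_+-c$ and $\eta\ge n^{-2/3}$,
$$v^T(G-\operatorname{diag}m)w\prec\sqrt{\frac{\operatorname{Im}\bar m}{n\eta}}+\frac1{n\eta}.$$
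The two conditions on $S$ hold here, so it remains to analyze $m$.

Suppose $\max_i|m_i(z)|\le3$. Then $(Sm)_i=\bar m+O(\omega)$, and so
$$m_i-m_j=m_im_j\big((Sm)_i-(Sm)_j\big)=O(\omega).$$
Also $\operatorname{Im}m_i=|m_i|^2(\eta+(S\operatorname{Im}m)_i)$. At an index minimizing $\operatorname{Im}m_i$ this gives $|m_i|\le1+O(\omega)$. Hence $\max_i|m_i|\le2$. By continuity, starting from large $|z|$, this bound holds everywhere.

Averaging $1+zm_i+m_i(Sm)_i=0$ over $i$, and using both conditions on $\gamma$, gives
$$1+z\bar m+\bar m^2=O(\omega^2).$$
At a real $z$ with $\operatorname{Im}\bar m>0$, all $\operatorname{Im}m_i$ are positive. The minimizing and maximizing indices then give $|\bar m|=1+O(\omega)$. Therefore $|z|\le|\bar m|+|\bar m|^{-1}+O(\omega^2)=2+O(\omega^2)$, which proves (a). Part (b) follows by applying delocalization to the rows of $K$.

The last display also gives $m_i=-1+O(|z-2|^{1/2}+\omega)$. This proves the first bound in (c), in fact for $\eta$ up to a small constant. The second follows from (a) and the resulting bound on $\operatorname{Im}\operatorname{tr}G(2+\mathrm in^\varepsilon\eta)$. ∎

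**Lemma A.2 (GOE exponential moment).** $\ \sup_n\mathbb E\exp\big(\sum_j(1+y_j(W)_-)^{-2}\big)<\infty$.

*Proof.* Superpose the spectra of independent GOE matrices of sizes $n$ and $n+1$ with the same entry variance. The even-numbered points form a GUE spectrum (Forrester and Rains, 2001). The function $f(y)=(1+y_-)^{-2}$ is nondecreasing and at most 1, so the GOE sum is at most 1 plus twice the GUE sum.

The GUE is determinantal, so $\mathbb E\exp(2\sum f(y_j))\le\exp(C\,\mathbb E\sum f(y_j))$. Its $2l$-th trace moment is at most $n4^ll^{-3/2}e^{Cl^3/n^2}$ (Anderson, Guionnet and Zeitouni, 2010, Section 3.3). Taking $l=\lceil n^{2/3}/u\rceil$ gives $\mathbb E\#\{y_j\ge-u\}\le Cu^{3/2}$ for $1\le u\le n^{2/3}$, and this bound is trivial for larger $u$. Hence $\mathbb E\sum f(y_j)\le C$. ∎

The next lemma adapts the argument of Lei (2016), which combines delocalization with eigenvalue counting. Write $\lambda^\flat=\max(\lambda,2-n^{-1/2})$.

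**Lemma A.3 (Perturbations unseen by the edge).** *Let $X$ be $\omega$-Wigner with $\omega\prec n^{-1/2}$. Let $\Delta$ be deterministic and symmetric, with $\|\Delta\|_F\prec n^{-1/2}$. Then, uniformly in $j$,*
$$\lambda_j((X+\Delta)^\circ)^\flat-\lambda_j(X)^\flat\prec n^{-3/4}.$$

*Proof.* Let $\Pi$ be the spectral projection of $X$ onto $[2-n^{-1/2}-\|\Delta\|,\infty)$. By Lemma A.1 its rank is $O_\prec(n^{1/4})$, and therefore
$$\|\Delta\Pi\|\prec n^{-7/8},\qquad \|V^T\Pi\|^2\prec n^{-3/4}.$$
The matrices $X$ and $X+(I-\Pi)\Delta(I-\Pi)$ have the same eigenvalues above $2-n^{-1/2}$. The latter is within $2\|\Delta\Pi\|$ of $X+\Delta$. Together with interlacing this gives the upper bound.

For the lower bound, suppose $\lambda=\lambda_j(X)>2-n^{-1/2}$. Take a unit vector $u\in\operatorname{span}(u_1,\dots,u_j)$ and put $u'=u-VV^Tu$. Both $u$ and $(X-\lambda)u$ lie in the range of $\Pi$, and $u^T(X-\lambda)u\ge0$. Thus
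$$u'^T(X+\Delta-\lambda)u'\ge-C\|V^T\Pi\|^2-3\|\Delta\Pi\|,\qquad |u'|_2^2\ge\tfrac12 ,$$
with overwhelming probability. The min–max principle finishes the proof. ∎

A sequence of real polynomials $\varphi=\varphi_n$ of degree $O(k_n)$ is an *edge polynomial* if $\psi(y)=\varphi(2+n^{-2/3}y)$ satisfies
$$|\psi(y)|\le C(1+y_-)^{-7}\quad\text{on }I_n=\{y:|2+n^{-2/3}y|\le a\},$$
and $|\psi^{(l)}(y)|\le C_l$ for $|y|\le n^{1/4}$ and every $l$. Edge polynomials are closed under products and linear combinations. Put $L_\varphi=\mathbf 1(\|W\|\le a)\operatorname{tr}\varphi(W)$.

We need a Green function comparison with a polynomial rate for slightly unequal variances. The method is that of Erdős, Yau and Yin (2012), in the continuous form of Lee and Schnelli (2015).

**Lemma A.4 (Comparison of moments).** *Let $X$ be $\omega$-Wigner with $\omega\prec n^{-1/2}$. Fix an edge polynomial $\varphi$ and an integer $m\ge1$. Let $Y$ be a random symmetric matrix of the same size as $X^\circ$, such that $\lambda_j(Y)^\flat-\lambda_j(X)^\flat\prec n^{-3/4}$ for all $j$, $\|Y\|\le a$ with overwhelming probability, and $\mathbb E(\operatorname{tr}\varphi(Y))^{2m}\le n^C$. Then*
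$$\mathbb E(\operatorname{tr}\varphi(Y))^m=\mathbb EL_\varphi^m+O(n^{-c}).$$

*Proof.* Fix a small $\tau>0$. Let $\hat\varphi$ be $\varphi$ times a smooth cutoff that equals 1 for $|y|\le n^\tau/2$ and 0 for $|y|\ge n^\tau$. Eigenvalues in $[-a,2-n^{-1/2}]$ contribute $O(n^{-1/6})$ to $\operatorname{tr}\varphi$. Counting the others dyadically by Lemma A.1 gives
$$\operatorname{tr}\hat\varphi(X)\prec1,\qquad \operatorname{tr}\varphi(Y)-\operatorname{tr}\hat\varphi(X)\prec n^{-5\tau}+n^{3\tau/2-1/12}.$$
The same truncation applies to $W$. So it suffices to compare $\mathbb EF(X)$ with $\mathbb EF(W)$, where $F=L^m$ and $L=\operatorname{tr}\hat\varphi$.

We evaluate everything at $X_u=\sqrt{1-u}\,X+\sqrt u\,W$, with $W$ independent of $X$. This matrix is again $\omega$-Wigner. Write $O_\tau(\zeta)$ for $O_\prec(n^{C\tau}\zeta)$.

*Derivatives.* The Helffer–Sjöstrand formula with a fourth order almost analytic extension gives
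$$\Phi:=\hat\varphi'(X_u)=\int G(z)\,\mu(dz).$$
Here $\mu$ is a complex measure of total mass zero, supported in $|E-2|\le\eta_0:=n^{\tau-2/3}$, $|\eta|\le n^{-2/3}$, with density $O(n^4\eta^4)$.

By Lemma A.1, the entries of $\mathcal R=G+I$ are $O_\prec(\sqrt{\eta_0})$ at height $\eta_0$. This holds simultaneously in $E$, by Lipschitz continuity. By the resolvent identity it persists when one symmetric pair of entries is changed by $O(n^{\tau-1/2})$. The function $\eta\operatorname{Im}G_{ii}$ increases with $\eta$, and $|\partial_\eta G_{ij}|\le\max_l\operatorname{Im}G_{ll}/\eta$. Integrating down from $\eta_0$ gives $\mathcal R_{ij}=O_\tau(1/(n|\eta|))$ on the support of $\mu$. Hence the $\mu$-integral of a product of $l$ entries of $\mathcal R$ is $O_\tau(n^{-l/3})$ for $1\le l\le4$.

Let $\partial=\partial_{ij}$ be the derivative in a symmetric pair of entries with $i\ne j$. Then
$$\partial L=2\Phi_{ij},\qquad \partial^2L=-2\int(G_{ii}G_{jj}+G_{ij}^2)\,d\mu,\qquad \partial^3L=\int(12G_{ii}G_{jj}G_{ij}+4G_{ij}^3)\,d\mu .$$
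Substitute $G=-I+\mathcal R$ and put $F'=mL^{m-1}$. Constants integrate to zero, so
$$\partial^2F=2F'(\Phi_{ii}+\Phi_{jj})+O_\tau(n^{-2/3}),\qquad \partial^3F=12F'\Phi_{ij}+O_\tau(n^{-2/3}). \tag{5}$$
In the same way, all derivatives of $F$ of orders one to four in a single entry, diagonal or not, are $O_\tau(n^{-1/3})$. This remains true after the entry change described above. These derivatives are also deterministically at most $n^C$, so the bounds pass to expectations and to Taylor remainders.

*Interpolation.* Let $K_{ij}$ be the third cumulant of $X_{ij}$ for $i\ne j$, and $K_{ii}=0$. The cumulant expansion gives
$$\frac d{du}\mathbb EF=-\frac1{2n}\sum_{i<j}\gamma_{ij}\,\mathbb E\partial_{ij}^2F-\frac{\sqrt{1-u}}4\sum_{i<j}K_{ij}\,\mathbb E\partial_{ij}^3F+O_\tau(n^{-1/3}). \tag{6}$$
Since $\|K\|_F\le Cn^{-1/2}$, Lemma A.1 gives
$$\sum_{i,j}K_{ij}\Phi_{ij}=\sum_l\hat\varphi'(\lambda_l)\,u_l^TKu_l=O_\tau(n^{-1/3}).$$
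By (5), the second sum in (6) is therefore $O_\tau(n^{-1/6})$.

For the first sum put $\Lambda_i=\mathbb EF'\Phi_{ii}=O_\tau(n^{-1/3})$, and let $\bar\Lambda$ be the average of the $\Lambda_i$. Delocalization gives $(X_u\Phi)_{ii}=2\Phi_{ii}+O_\tau(n^{-1})$. On the other hand, the cumulant expansion and (5) give
$$\mathbb EF'(X_u\Phi)_{ii}=\frac1{2n}\sum_{j\ne i}\mathbb E\partial_{ij}^2F+O_\tau(n^{-5/6})=\Lambda_i+\bar\Lambda+O_\tau(n^{-2/3}).$$
Hence $\Lambda_i=\bar\Lambda+O_\tau(n^{-2/3})$. The first term of (6) is then
$$O_\tau\big(n\omega^2n^{-1/3}+n\omega n^{-2/3}\big)=O_\tau(n^{-1/6}).$$
Integrate over $u$ and take $\tau$ small. ∎

### A.2. Removing the conditioning

Write $\mathbb E_d$ for expectation under the uniform law on $\mathcal G(d)$, and $\mathbb E_p$ for expectation under independent edges with probabilities $p=(p_e)$. In this section and the next, $H$ is always defined by (2) with the fixed matrix $P$ of $d$, whatever the degrees of $A$.

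For a pair $e=\{i,j\}$ put $x_e=x_i+x_j$, and define
$$q(x)=\frac12\sum_e\sigma_e^2x_e^2,\qquad \mathcal E(x)=\sum_e\sigma_e^2(1-\cos x_e),\qquad Z=\int_{\mathbb R^n}e^{-q(x)}dx .$$
Theorem 1.4 of Barvinok and Hartigan (2013), with the two-sided bound on its correction factor stated after it, gives
$$(2\pi)^n\,\mathbb P_P(A\in\mathcal G(d))\ge cZ. \tag{7}$$

Let $\nu_0$ be the Gaussian law with density $e^{-q}/Z$. Its covariance is at most $(C/n)I$, since $q(x)\ge cn|x|_2^2$. Let $\nu$ be the measure with density $e^{-\mathcal E}/Z$ on the torus $\mathbb T^n=(-\pi,\pi]^n$. Put
$$\ell(x)=n^{-2}\sum_e(1-2P_e)x_e,\qquad M=M(x)=\max\{1,\ \sqrt n\,|x|_\infty,\ n|\ell(x)|\},$$
$$\Omega=\{x:\ |x|_4\le n^{-1/5},\ |\ell(x)|\le n^{-7/10}\}.$$
On $\Omega$ we have $M\le n^{3/10}$. Gaussian concentration gives
$$\nu_0(|x|_4\ge Cn^{-1/4}+u)\le e^{-cnu^2},\qquad \nu_0(M\ge u)\le Cne^{-cu^2},\qquad \nu_0(\Omega^c)\le e^{-cn^{3/5}}. \tag{8}$$

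**Lemma A.5 (Fourier weights).** *For $f\ge0$ we have $\int_\Omega f\,d\nu\le C(\int f^2d\nu_0)^{1/2}$. The complement of $\Omega\cup(\Omega+\pi\mathbf 1)$ in $\mathbb T^n$ has $\nu$-mass at most $e^{-cn^{3/5}}$.*

*Proof.* We have $\mathcal E(x)\ge q(x)-n|x|_4^4$. Let $\mathcal B=\{|x|_4\le c_0\}$. For a small constant $c_0$, (8) gives $\int_{\mathcal B}e^{2n|x|_4^4}d\nu_0\le C$. Cauchy–Schwarz proves the first claim, even with $\mathcal B$ in place of $\Omega$. In particular $\nu(\mathcal B)\le C$ and $\nu(\mathcal B\setminus\Omega)\le e^{-cn^{3/5}}$.

Let $\bar\nu$ be $\nu$ normalized to a probability measure. It is invariant under $x\mapsto x+\pi\mathbf 1$. It now suffices to show that
$$\bar\nu\big(\mathcal B\cup(\mathcal B+\pi\mathbf 1)\big)\ge1-e^{-cn^{3/4}}.$$

The cube $|x|_\infty\le1/n$ shows that $\int e^{-\mathcal E}\ge c(2/n)^n$. Hence $\bar\nu(\mathcal E>3n\log n)\le e^{-n}$. If $\zeta$ is the average of the numbers $e^{\mathrm ix_i}$, then
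$$\sum_{i,j}\big(1-\cos(x_i+x_j)\big)=n\sum_i|e^{\mathrm ix_i}-\zeta|^2+2n^2(\operatorname{Im}\zeta)^2 .$$
So $\mathcal E\le3n\log n$ forces $x$ or $x-\pi\mathbf 1$ to have squared Euclidean norm at most $C\log n$. By symmetry consider the first case.

Given the other coordinates, $x_i$ has density proportional to $\exp(|\zeta_i|\cos(x_i+\arg\zeta_i))$, where $\zeta_i=\sum_{j\ne i}\sigma_{ij}^2e^{\mathrm ix_j}$. The event that some $i$ has both $|\zeta_i|\ge cn$ and $|x_i+\arg\zeta_i|>n^{-1/8}$ (modulo $2\pi$) therefore has probability at most $e^{-cn^{3/4}}$. If $|x|_2^2\le C\log n$, then $|\zeta_i|\ge cn$ and $|\arg\zeta_i|\le C\sqrt{\log n/n}$ for all $i$. Outside the exceptional event we get $|x|_\infty\le2n^{-1/8}$, and so $|x|_4^4\le|x|_\infty^2|x|_2^2=o(1)$. ∎

**The tilted models.** For $x\in\Omega$ define
$$p_e(x)=\frac{P_ee^{\mathrm ix_e}}{1-P_e+P_ee^{\mathrm ix_e}},\qquad p_e(x,t)=\operatorname{Re}p_e(x)+t\operatorname{Im}p_e(x),$$
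$$\theta=\theta(t)=1-C_1(1+t^2)M^2/n,\qquad R=c_1\sqrt n/M .$$
We choose $C_1$ large and then $c_1$ small. Note that $p(x,\mathrm i)=p(x)$ and $\theta(\mathrm i)=1$. The factor $\theta$ will keep the spectrum near $[-2,2]$ for large real $t$ without changing the value at $t=\mathrm i$.

Taylor expansion gives $\operatorname{Re}p_e=P_e+O(x_e^2)$ and $\operatorname{Im}p_e=\sigma_e^2x_e+O(|x_e|^3)$. For real $|t|\le R$ we therefore have $p_e(x,t)\in[\delta/2,1-\delta/2]$ and $\theta\in[1/2,1]$. Write $\mathbb E_{x,t}=\mathbb E_{p(x,t)}$. Under this law,
$$H=X+tN_x+\Delta,\qquad N_x=n^{-1/2}\big(\operatorname{diag}(x)\Sigma+\Sigma\operatorname{diag}(x)\big), \tag{9}$$
where $X$ is centered and $\Delta$ is deterministic, with $\Delta_e=O(x_e^2/\sqrt n)$ and $\Delta_{ii}=-t(N_x)_{ii}$. Using (4),
$$\|N_x\|\le M,\qquad \|tN_x^\circ\|\le n^{-9},\qquad \|\Delta\|\le Cn^{-2/5},\qquad \|\Delta\|_F\le C(M^2+|t|M)n^{-1/2}. \tag{10}$$
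Moreover
$$n\operatorname{Var}X_e=1+t(1-2P_e)x_e+O\big((1+t^2)x_e^2\big).$$
Since $|\ell(x)|\le M/n$, the matrix $X$ is $\omega$-Wigner with $\omega=C\sqrt{1+t^2}\,M/\sqrt n$. This constant $C$ does not depend on $C_1$ or $c_1$.

Next put
$$Q_x=(U^TN_xV)^T(U^TN_xV),\qquad Q=\int Q_x\,d\nu_0\succeq0 .$$
For unit vectors $v,v'$, the linear maps $x\mapsto U^TN_xv$ and $x\mapsto v'^TN_xv$ have norm at most 1. This follows from (4) and $|\Sigma v|_\infty\le\sqrt n/2$. By the Hanson–Wright inequality and Gaussian tails, the entries of $Q_x-Q$ and of $V^TN_xV$ are $O_\prec(n^{-1/2})$ under $\nu_0$. Thus
$$\Omega_0=\{x\in\Omega:\ M\le\log n,\ \ \|Q_x-Q\|_F+\|V^TN_xV\|_F\le n^{-1/3}\}$$
has overwhelming $\nu_0$-probability. We call $(x,t)$ *typical* if $x\in\Omega_0$ and $t$ is real with $|t|\le\log n$. For typical pairs, $\omega\prec n^{-1/2}$, $\|\Delta\|_F\prec n^{-1/2}$ and $1-\theta\prec n^{-1}$.

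Let $F(Y,t)$ be a polynomial in a scalar $t$ and the entries of a real symmetric $n\times n$ matrix $Y$. Call it *admissible* if its total degree is $O(k_n)$ and, for $\|Y\|\le n$ and complex $|t|\le n$,
$$|F(Y,t)|\le n^C\exp\Big(Ck_n\sqrt{(\|Y^\circ\|-2-h)_+}\Big). \tag{11}$$
If $\varphi$ has degree $O(k_n)$ and is bounded by $n^C$ on $[-2-h,2+h]$, then $\|\varphi(Y^\circ)\|$ obeys (11), by Chebyshev's growth inequality. Products of a fixed number of admissible polynomials are admissible.

**Lemma A.6 (Bound along the real path).** *Uniformly in $x\in\Omega$ and real $|t|\le R$, we have $\|\theta H^\circ\|\le2+h$ with overwhelming probability. For admissible $F$ we also have $\mathbb E_{x,t}|F(\theta H,t)|^2\le n^C$.*

*Proof.* By Lemma A.1(a), a median of $\|X\|$ is at most $2+C\omega^2+n^{-1/2}$. Let $\xi\ge0$ be the excess of $\|X\|$ over this median. The norm is a convex Lipschitz function of independent entries of size $O(n^{-1/2})$, so Talagrand's inequality gives $\mathbb P(\xi\ge u)\le4e^{-cnu^2}$.

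For large $C_1$ we have $\theta(2+C\omega^2)\le2$. Hence (9) and (10) give $\|\theta H^\circ\|\le2+h/2+\xi$, which proves the first claim. The exponent in (11) vanishes unless $\xi\ge h/2$. In that case it is at most
$$Ck_n\sqrt\xi\le C(\log n)^{-1/2}\,n\xi^2 .$$
The tail bound on $\xi$ gives the second claim. ∎

**Lemma A.7 (Transfer to fixed degrees).** *Let $F$ be admissible, let $|\mu_n|\le n^C$, and fix $\kappa>0$. Suppose $\mathbb E_{x,t}F(\theta H,t)=\mu_n+O(n^{-\kappa})$ uniformly over typical $(x,t)$. Then*
$$|\mathbb E_dF(H,\mathrm i)-\mu_n|\le n^{-\kappa+o(1)}.$$

*Proof.* Put $f(A)=F(H,\mathrm i)-\mu_n$, a polynomial of degree at most $k=O(k_n)$ in the edge indicators. Fourier inversion gives
$$\mathbb E_df=\frac1{(2\pi)^n\mathbb P_P(A\in\mathcal G(d))}\int_{\mathbb T^n}\mathbb E_P\big[f(A)\,e^{\mathrm ix^T(A\mathbf 1-d)}\big]\,dx. \tag{12}$$
The integrand is invariant under $x\mapsto x+\pi\mathbf 1$, because degree sums are even. We will use
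$$|1-P_e+P_ee^{\mathrm ix_e}|\le\exp\big(-\sigma_e^2(1-\cos x_e)\big).$$

First consider $x$ outside $\Omega\cup(\Omega+\pi\mathbf 1)$. The polynomial $u\mapsto F(uH,\mathrm i)$ is bounded by $n^C$ on $[-1/n,1/n]$, so $\max|f|\le e^{Ck_n\log n}$. Write $f=\sum_{|S|\le k}c_S\prod_{e\in S}A_e$. Möbius inversion gives $|c_S|\le2^k\max|f|$, and there are at most $n^{2k}$ terms. By independence, the integrand is at most $e^{Ck_n\log n}e^{-\mathcal E(x)}$ in absolute value. By (7) and Lemma A.5, this region contributes at most $e^{-cn^{3/5}}$ to (12).

For $x\in\Omega$ define
$$g_x(t)=\mathbb E_{x,t}F(\theta(t)H,t)-\mu_n .$$
This is a polynomial in $t$ of degree at most $3k$, and $g_x(\mathrm i)=\sum_Sc_S\prod_{e\in S}p_e(x)$. The integrand in (12) thus equals $g_x(\mathrm i)\,\mathbb E_Pe^{\mathrm ix^T(A\mathbf 1-d)}$. Consequently
$$|\mathbb E_df|\le C\int_\Omega|g_x(\mathrm i)|\,d\nu+e^{-cn^{3/5}}.$$

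Let $\mathfrak g$ be the Green function of $\mathbb C\setminus[-R,R]$ with pole at infinity. Then $\mathfrak g(\mathrm i)=\operatorname{arcsinh}(1/R)\le1/R$. The function $\log|g_x|-3k\mathfrak g$ is subharmonic and bounded above on this domain. Hence
$$\log|g_x(\mathrm i)|\le\frac{3k}R+\int_{-R}^R\log|g_x|\,d\varpi ,$$
where $\varpi$ is harmonic measure seen from $\mathrm i$. Comparison with the upper half-plane, where harmonic measure is the Cauchy law, gives $\varpi(|t|>\log n)\le1/\log n$.

By Lemma A.6, $|g_x|\le n^C$ on $[-R,R]$. For $x\in\Omega_0$ we also have $|g_x|\le Cn^{-\kappa}$ on $[-\log n,\log n]$. Therefore
$$|g_x(\mathrm i)|\le\big(Cn^{-\kappa}+n^C\mathbf 1(x\notin\Omega_0)\big)\exp\big(CM(\log n)^{1/4}\big).$$
By (8), every fixed moment of the exponential factor under $\nu_0$ is $\exp(O((\log n)^{3/4}))=n^{o(1)}$. Lemma A.5 and Cauchy–Schwarz complete the proof. ∎

### A.3. Proof of the asymptotic distribution

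*Proof of Theorem 3.1.* Passing to the complement graph preserves (A1) and changes $H$ to $-H$. So we treat only the upper edge.

**Step 1: a norm bound.** Let $k=\lfloor k_n\rfloor$ and
$$F(Y)=n^{-2}\operatorname{tr}T_k\big(Y^\circ/(2+h)\big)^2 .$$
This is admissible and nonnegative, and Lemma A.6 gives $\mathbb E_{x,t}F(\theta H)\le2/n$. Lemma A.7 with $\mu_n=0$ gives $\mathbb E_dF(H)\le1$. If $\|H^\circ\|>a$, then $F(H)\ge n^{-2}e^{ck_n\sqrt h}$. Hence $\mathbb P_d(\|H^\circ\|\le a)\to1$.

**Step 2: the edge of $H^\circ$.** Let $\varphi$ be an edge polynomial and fix $m$. The statistic $(\operatorname{tr}\varphi(Y^\circ))^m$ is admissible. For typical $(x,t)$ we have $\theta H^\circ=(X+\Delta)^\circ+O_\prec(n^{-1})$. By Lemmas A.3 and A.6, Lemma A.4 applies to $\theta H^\circ$. Lemma A.7 then gives
$$\mathbb E_d(\operatorname{tr}\varphi(H^\circ))^m-\mathbb EL_\varphi^m\to0 .$$
By polarization the same holds for joint moments of finitely many edge polynomials. By Lemma A.2, the variables $L_\varphi$ have uniformly bounded exponential moments near the origin. So every subsequence has a further subsequence along which the two vectors of statistics converge to the same law.

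We now approximate indicators by edge polynomials. Fix $s\in\mathbb R$ and $b>0$, and put
$$\chi(y)=T_k\big((2+n^{-2/3}y)/a\big),\qquad k=\big\lceil b\,n^{2/3}\sqrt{a^2-4}\,\big\rceil=O(k_n).$$
On $I_n$ we have $|\chi|\le1$. For $|y|\le n^{1/4}$, $\chi$ is the cosine of a phase whose first derivative is $-b+o(1)$ and whose higher derivatives are $o(1)$. So $\chi$ has a zero $y_0$ within $2/b$ of $s$.

Let $\psi_s$ be the distribution function of the probability density on $I_n$ proportional to $(\chi(y)/(y-y_0))^8$. This is a polynomial of degree at most $8k$. By dominated convergence,
$$b\int_{I_n}\Big(\frac{\chi(y)}{b(y-y_0)}\Big)^8dy\to\int_{\mathbb R}\Big(\frac{\sin u}u\Big)^8du .$$
Therefore $|\psi_s(y)-\mathbf 1(y>y_0)|\le C|b(y-y_0)|^{-7}$ on $I_n$, with $C$ absolute, and $\psi_s$ defines an edge polynomial.

Given a small $\varepsilon>0$, take $b$ so large that
$$|\psi_s(y)-\mathbf 1(y>s)|\le\varepsilon(1+|y-s|)^{-7}\qquad\text{for }y\in I_n,\ |y-s|\ge\varepsilon .$$
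Put $\psi^+=\psi_{s-\varepsilon}/(1-\varepsilon)$ and $\psi^-=\psi_{s+\varepsilon}(\psi_{s+\varepsilon}-\varepsilon)$. On $I_n$,
$$\psi^-\le\mathbf 1(y>s)\le\psi^+,\qquad \psi^+-\psi^-\le C_s\varepsilon(1+y_-)^{-7}+2\cdot\mathbf 1(|y-s|\le2\varepsilon).$$

For the GOE, $\sum_j(\psi^+-\psi^-)(y_j)$ tends to zero in probability as $n\to\infty$ and then $\varepsilon\to0$. This follows from Lemma A.2 and the continuity of the laws of the $\mathfrak a_j$. By the first paragraph of this step, the same is true for $H^\circ$. In view of Step 1, the counts $\#\{j:y_j(H^\circ)>s\}$ at finitely many points $s$ therefore have the same joint limit as for the GOE. Thus, for fixed $k$,
$$(y_j(H^\circ))_{j\le k}\ \text{ converges in distribution to }\ (\mathfrak a_j)_{j\le k}. \tag{13}$$

**Step 3: the coupling to the removed subspace.** Put $\eta=n^{-7/15}$, $z=2+\mathrm i\eta$, $\zeta=n^{1/100}\sqrt\eta$, and
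$$B=U^THV,\qquad \Gamma=B^T(H^\circ-z)^{-1}B .$$
We claim that, with $\mathbb P_d$-probability tending to one,
$$\|\Gamma+I-Q\|+\|V^THV\|\le\zeta. \tag{14}$$

With $k=\lfloor k_n\rfloor$, consider the polynomial
$$\rho(\lambda)=\frac{1-T_k(\lambda/a)/T_k(z/a)}{\lambda-z}.$$
Since $|\operatorname{Im}\arccos(z/a)|\ge c\eta/\sqrt h$, we have $|T_k(z/a)|\ge\exp(cn^{1/5})$. So $\rho$ is within $n^{-10}$ of $(\lambda-z)^{-1}$ on $[-a,a]$. For real $t$ define
$$F(Y,t)=\big\|V^TYU\rho(Y^\circ)U^TYV+I+t^2Q\big\|_F^2+\|V^TYV\|_F^2 .$$
This is a real polynomial in $Y$ and $t^2$, and it is admissible. Its value at $t=\mathrm i$ is the same sum of squares with $t^2$ replaced by $-1$.

We show that $F(\theta H,t)\prec\eta$ for typical $(x,t)$. By Lemmas A.6 and A.7 this gives $\mathbb E_dF(H,\mathrm i)\le n^{o(1)}\eta$. Then (14) follows from Markov's inequality and Step 1.

Let $G=(X-z)^{-1}$ and $G_0=(X^\circ-z)^{-1}$. Let $K=t\,UU^TN_xV$ and $B_0=U^T((X-z)V+K)$. The matrix $K$ is deterministic, with $V^TK=0$, $K^TK=t^2Q_x$ and $\|K\|\prec1$. The Schur complement formula reads
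$$UG_0U^T=G-GV(V^TGV)^{-1}V^TG .$$
It gives
$$B_0^TG_0B_0=V^TXV-zI+K^TGK-(I+K^TGV)(V^TGV)^{-1}(I+V^TGK).$$
Hoeffding's inequality gives $V^TXV\prec n^{-1/2}$. Applying Lemma A.1(c) to the columns of $V$ and $K$, we obtain
$$B_0^TG_0B_0=-I-t^2Q_x+O_\prec(\sqrt\eta).$$
Since $B_0$ is real, taking imaginary parts gives $\|G_0B_0\|^2\prec\eta^{-1/2}$.

By (9) and (10), both $\theta H^\circ-X^\circ$ and $\theta B-B_0$ are $O_\prec(n^{-1/2})$, which is polynomially smaller than $\eta$. The resolvent identity therefore gives
$$\theta^2B^T(\theta H^\circ-z)^{-1}B-B_0^TG_0B_0\prec n^{-1/2}\eta^{-1/2}+n^{-1/2}\eta^{-1/4}+n^{-1}\eta^{-1}\prec\sqrt\eta .$$
Finally, $t^2(Q_x-Q)$ and $V^THV$ are $O_\prec(n^{-1/3})$ by the definition of $\Omega_0$, and $V$ has only $O(\log^2n)$ columns. Hence $F(\theta H,t)\prec\eta$, and (14) is proved.

**Step 4: undoing the compression.** Let $(\mu_l,w_l)$ be the eigenpairs of $H^\circ$. Put $b_l=B^Tw_l$ and $\kappa_l=2-\mu_l$. Work on the event that (14) holds and $|\kappa_j|\le\eta/2$ for $j\le k$. By (13) its probability tends to one. Since $Q\succeq0$,
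$$\operatorname{Im}\Gamma=\sum_l\frac{\eta\,b_lb_l^T}{\kappa_l^2+\eta^2}\preceq\zeta I,\qquad -\operatorname{Re}\Gamma=\sum_l\frac{\kappa_l\,b_lb_l^T}{\kappa_l^2+\eta^2}\preceq(1+\zeta)I .$$
Call $l$ *near* if $\kappa_l<2\eta$, and *far* otherwise. The first bound gives $\sum_{\rm near}b_lb_l^T\preceq5\eta\zeta I$.

Let $|\lambda-2|\le\eta$. For far $l$,
$$0<\frac1{\lambda-\mu_l}\le\frac1{\kappa_l-\eta}\le\frac{\kappa_l+3\eta}{\kappa_l^2+\eta^2},$$
and the last expression is positive for all $l$. Thus
$$V^THV-\lambda I+\sum_{\rm far}\frac{b_lb_l^T}{\lambda-\mu_l}\preceq(\zeta-\lambda+1+4\zeta)I\preceq-\tfrac12I .$$

In $H-\lambda$, take Schur complements to eliminate first the far eigenvectors and then the columns of $V$. Both eliminated blocks are negative definite, so the number of positive eigenvalues is unchanged. What remains is $\operatorname{diag}(\mu_l-\lambda)_{\rm near}$ plus a positive semidefinite matrix of norm at most $10\eta\zeta$. For $j\le k$ and $\lambda=\mu_j+10\eta\zeta$, it has fewer than $j$ positive eigenvalues. Together with interlacing this gives
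$$\mu_j\le\lambda_j(H)\le\mu_j+10\eta\zeta .$$
Since $\eta\zeta=n^{-0.69}=o(n^{-2/3})$, the theorem follows from (13). ∎

### A.4. Proof of level and power

*Proof of Corollary 3.2.* By Theorem 1.3 of Chatterjee, Diaconis and Sly (2011), with probability $1-O(n^{-2})$ equation (1) has a solution within $O(\sqrt{\log n/n})$ of the true parameter in the maximum norm. So (A1) holds for a fixed $\delta$ with probability tending to one. Condition on the degrees and use the uniformity in Theorem 3.1. A union bound over the two spectral edges gives the level. ∎

*Proof of Theorem 3.3.* Let $\beta$ solve (1), and put $J_\xi=\operatorname{diag}(e^{\mathrm i\xi\beta_i})$. Since $\operatorname{sech}(u/2)=\int e^{\mathrm i\xi u}\operatorname{sech}(\pi\xi)\,d\xi$,
$$A-P=\frac{\sqrt n}2\int J_\xi HJ_\xi\operatorname{sech}(\pi\xi)\,d\xi .$$
Each $J_\xi$ is unitary, so $\|A-P\|\le\sqrt n\,\|H\|/2$. The lower bound follows from $\|A-P^*\|=O_P(\sqrt n)$.

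For the block model, suppose that $\|P^*-P(\beta)\|=o(n)$ along a subsequence, for some $\beta=\beta^{(n)}$. Let $b_k$ be a median of $\beta$ on community $k$. The average of $P^*-P(\beta)$ over any product of two sets of size at least $cn/2$ is $o(1)$. Apply this to the upper halves of communities $k$ and $l$, ordered by $\beta_i$, and then to their lower halves. Monotonicity gives $b_k+b_l\to\operatorname{logit}B_{kl}$ for all $k,l$, which is the excluded case. In every other case $D_n\ge c'n$ for some $c'>0$. ∎
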